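\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cross}{\mathrm{Cross}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Stretched exponential decay of subcritical crossings\\ for the random plane wave}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random plane wave is the centered Gaussian field $f$ on $\R^2$ with covariance $J_0(|x-y|)$. Its excursion sets $\{f>\ell\}$ undergo a percolation phase transition at $\ell=0$. Muirhead, Rivera and Vanneuville, who proved this, asked whether for $\ell>0$ the probability of crossing a square of side $R$ decays exponentially, as it does in Bernoulli percolation. We show that it does not, at any level: for large $R$ the probability lies between $\exp(-CR^{3/4}\log R)$ and $\exp(-cR^{1/2})$. The upper bound rests on a sprinkled decoupling inequality with Gaussian error that holds for every continuous Gaussian process, which answers a question of Muirhead. The same inequality gives exponential decay for all smooth, symmetric, non-degenerate planar fields whose covariance is $O(|x|^{-\alpha})$ for some $\alpha>1$.
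\end{abstract}

\section{Introduction and the main result}
\label{S1}

\subsection{Introduction}
\label{S1.1}

Berry \cite{Be77} proposed the random plane wave as a local model for high-energy eigenfunctions of chaotic billiards. It is the centered stationary Gaussian field $f$ on $\R^2$ with covariance
\[
\E[f(0)f(x)]=\int_{S^1}e^{i\theta\cdot x}\,\sigma(d\theta)=J_0(|x|),
\]
where $\sigma$ is the uniform probability measure on the unit circle. Its samples solve the Helmholtz equation $\Delta f+f=0$. The correlations oscillate and decay slowly:
\begin{equation}\label{eq:bessel}
J_0(r)=\sqrt{\frac{2}{\pi r}}\cos\Big(r-\frac\pi4\Big)+O(r^{-3/2}),\qquad r\to\infty .
\end{equation}
This removes most of the usual tools of percolation theory. The FKG inequality fails because the covariance changes sign. There is no finite energy property, because $f$ is analytic and hence determined by its values on any disc.

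Nevertheless, Bogomolny and Schmit \cite{BS02,BS07} predicted that the excursion sets $\{f>\ell\}$ behave at large scales like Bernoulli percolation, with $\ell=0$ as the critical point. The reasoning is that the oscillations in \eqref{eq:bessel} should compensate for the slow decay. For fields with positive and rapidly decaying correlations, the basic part of this picture is now rigorous. Beffara and Gayet \cite{BG17} proved box-crossing estimates at level zero. Rivera and Vanneuville \cite{RV20} and Muirhead and Vanneuville \cite{MV20} proved that crossing probabilities decay exponentially at every positive level, in analogy with Kesten's work \cite{Ke80}.

Slowly decaying \emph{positive} correlations can destroy exponential decay. This was quantified by Goswami, Rodriguez and Severo \cite{GRS22} for the free field on $\Z^3$, and by Muirhead and Severo \cite{MS24} for a class of smooth fields. For example, the planar field with covariance $(1+|x|^2)^{-\alpha/2}$ has exponential decay if and only if $\alpha>1$. In these works the subexponential rate is given by the cost of raising the field along a straight segment.

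Less is known about the random plane wave. Muirhead, Rivera and Vanneuville \cite{MRV23} proved that its critical level is zero, and that at positive levels a square of side $R$ is crossed with probability at most $C\exp(-c\sqrt{\log R})$. Muirhead \cite{Mu23} later found a sprinkled decoupling inequality which applies to this field. Its error term is polynomial, and so are the bounds it yields by renormalization. The authors of \cite{MRV23} expected exponential decay and posed it as an open problem \cite[Question 1.14]{MRV23}. Straight segments support this expectation. Indeed, $\int_0^Rf(t,0)\,dt$ has variance $O(R)$, so a given segment of length $R$ lies in $\{f>\ell\}$ with probability at most $e^{-cR}$. Our main result shows that exponential decay nevertheless fails, and that the decay is stretched exponential.

\subsection{Main result}
\label{S1.2}

Let $\Cross_\ell(R,R')$ be the event that $\{f>\ell\}\cap([0,R]\times[0,R'])$ contains a path from the left side of the rectangle to its right side. We abbreviate $\Cross_\ell(R)=\Cross_\ell(R,R)$.

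\begin{theorem}\label{thm:main}
Let $f$ be the random plane wave and let $\ell>0$. There are $c,C\in(0,\infty)$ such that for all sufficiently large $R$,
\[
\exp\big(-CR^{3/4}\log R\big)\le \P[\Cross_\ell(R)]\le \exp\big(-cR^{1/2}\big).
\]
\end{theorem}

The effect is visible in typical samples. In subcritical Bernoulli percolation, the largest diameter of a cluster in a box of side $N$ is of order $\log N$. For the random plane wave it is larger.

\begin{corollary}\label{cor:largest}
Let $f$ be the random plane wave, let $\ell>0$, and let $L_N$ be the largest diameter of a connected component of $\{f>\ell\}\cap[-N,N]^2$. There are $c,C\in(0,\infty)$ such that almost surely, for all sufficiently large $N\in\N$,
\[
c\Big(\frac{\log N}{\log\log N}\Big)^{4/3}\le L_N\le C(\log N)^2 .
\]
\end{corollary}

Question 1.14 of \cite{MRV23} also asks under which conditions a general planar field has exponential decay. Our upper bound applies to the class of fields considered there, which we call admissible (Definition \ref{def:admissible}).

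\begin{theorem}\label{thm:general}
Let $f$ be an admissible field. Suppose that for some $C_0>0$ and $\alpha\in(0,\infty)\setminus\{1\}$,
\begin{equation}\label{eq:decay}
\E[f(0)f(x)]\le C_0|x|^{-\alpha}\qquad\text{for all }x\ne0 .
\end{equation}
Then for every $\ell>0$ there is $c>0$ such that $\P[\Cross_\ell(R)]\le\exp(-cR^{\alpha\wedge1})$ for all sufficiently large $R$.
\end{theorem}

By the example from \cite{MS24} mentioned above, the condition $\alpha>1$ for exponential decay cannot be relaxed.

\subsection{Discussion}
\label{S1.3}

The upper bounds follow the scheme by which Drewitz and Erhard \cite{DE16} control clusters of bad vertices for random interlacements. That scheme has three ingredients: a seed estimate at a single scale, Sznitman's cascading events \cite{Sz12}, and a decoupling inequality whose constants are explicit enough to make the total sprinkling negligible. Our seed estimate comes from \cite{MRV23}. To reach exponential decay we let the ratio of consecutive scales tend to $2$, as in Popov and Teixeira \cite{PT15} and Popov and R\'ath \cite{PR15}. The new ingredient is the decoupling inequality, Proposition \ref{prop:decoupl}. It gives a positive answer to \cite[Question 1.6]{Mu23}.

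The other step in \cite{DE16} is to reroute paths through well-connected regions while keeping their energy under control. Our lower bound also reroutes a path, but with the aim of lowering its cost, and the construction is specific to the Helmholtz equation. A wave of unit amplitude can be produced in a tube of width $w$ and length up to $w^2$ at a cost of order $w$. One such beam does not give a long path, because its crests run across the tube. However, where three beams at angles of $60$ degrees overlap with suitable phases, their sum is positive on a kagome lattice, and a path can move in any direction. We place thin beams across a wide one, and still thinner beams across the thin ones. The path advances through the triple overlaps, and passes from one overlap to the next along the crests of the wide beam. The individual beams are the classical Knapp examples of Fourier restriction theory, see \cite{St93}. Nested families of tubes are also familiar there, for instance from the train track examples in \cite{GIOW20}.

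The exponents $1/2$ and $3/4$ in Theorem \ref{thm:main} do not match, and we do not determine the true one. Our results concern rare events at a fixed positive level, so they do not contradict the predictions of \cite{BS02,BS07} on critical exponents.

\medskip

Section \ref{S2} fixes notation, recalls what we need about the model and states the decoupling inequality. In Section \ref{S3} we reduce the results above to two propositions, which are proved in Sections \ref{S4} and \ref{S5}. The decoupling inequality is proved in Appendix \ref{A}.

\section{Notation and introduction to the model}
\label{S2}

\subsection{Basic notation}
\label{S2.1}

We write $|\cdot|$ for the Euclidean norm and $B(x,r)$ for the closed ball. For $v\in\R^2$, the vector $v^\perp$ is the rotation of $v$ by $\pi/2$. A path is a continuous image of $[0,1]$. For compact $U\subset\R^d$, a set $A\subset C(U)$ is \emph{increasing} if $\varphi\in A$ and $\varphi'\ge\varphi$ imply $\varphi'\in A$.

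We define excursion sets by strict inequalities, so that connection events are open subsets of $C(U)$. Since our main results hold at every positive level, they hold for $\{f\ge\ell\}$ as well. The letters $c,C$ denote positive finite constants that may change at each occurrence, while numbered constants keep their values.

\subsection{The random plane wave and admissible fields}
\label{S2.2}

The Cameron--Martin space $\mathcal H$ of the random plane wave consists of the functions
\begin{equation}\label{eq:herglotz}
h(x)=\re\int_{S^1}e^{i\theta\cdot x}\phi(\theta)\,\sigma(d\theta),\qquad \phi\in L^2(\sigma;\mathbb C).
\end{equation}
The norm $\|h\|_{\mathcal H}$ is the least value of $\|\phi\|_{L^2(\sigma)}$ in such a representation. It is invariant under translations of $h$. By the Cameron--Martin theorem \cite[Chapter 14]{Ja97}, the law of $f+h$ has a density with respect to the law of $f$, and this density has second moment $\exp(\|h\|_{\mathcal H}^2)$. The Cauchy--Schwarz inequality therefore gives, for every Borel set $A$,
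\begin{equation}\label{eq:CM}
\P[f\in A]\ge \P[f+h\in A]^2\exp\big(-\|h\|_{\mathcal H}^2\big).
\end{equation}
By the Borell--TIS inequality \cite[Theorem 2.1.1]{AT07}, the supremum of $|f|$ over a unit square has a Gaussian tail. A union bound then provides $C_1$ such that
\begin{equation}\label{eq:sup}
\P\Big[\sup_{[0,R]^2}|f|< C_1\sqrt{\log R}\Big]\ge\frac12\qquad\text{for all }R\ge2 .
\end{equation}

\begin{definition}\label{def:admissible}
A centered stationary Gaussian field $f$ on $\R^2$ is admissible if
\begin{enumerate}[label=(\alph*),noitemsep]
\item $f$ is almost surely of class $C^3$;
\item the vector $(f(0),f(x),\nabla f(0),\nabla f(x))$ is non-degenerate for every $x\neq0$;
\item $\E[f(0)f(x)]\to0$ as $|x|\to\infty$;
\item the law of $f$ is invariant under the reflections in the axes and the rotation by $\pi/2$.
\end{enumerate}
\end{definition}

The random plane wave is admissible \cite[Example 1.4]{MRV23}. The only percolation result that we import is the following.

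\begin{theorem}[{\cite[Theorem 1.7]{MRV23}}]\label{thm:MRV}
If $f$ is admissible, there is a sequence $R_k\to\infty$ such that $\P[\Cross_\ell(R_k,aR_k)]\to0$ for every $\ell>0$ and $a>0$.
\end{theorem}

\subsection{A decoupling inequality}
\label{S2.3}

In the next statement the process need not be stationary or centered. Finite sets $U_i$ are allowed, so the statement covers all Gaussian vectors.

\begin{proposition}[Decoupling inequality]\label{prop:decoupl}
Let $U_1,\dots,U_m\subset\R^d$ be compact and let $f$ be a continuous Gaussian process on their union. Let $\kappa>0$ satisfy
\[
\Cov(f(x),f(y))\le\kappa\qquad\text{for all }x\in U_i,\ y\in U_j,\ i\ne j .
\]
Then for all increasing Borel sets $A_i\subset C(U_i)$ and all $\varepsilon>0$,
\begin{equation}\label{eq:decoupl}
\P\big[f\in A_i\text{ for all }i\big]\le\prod_{i=1}^m\P[f+\varepsilon\in A_i]+(m+1)\exp\Big(-\frac{\varepsilon^2}{8\kappa}\Big).
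\end{equation}
\end{proposition}

\begin{remark}
For $m=2$, and with $\kappa$ bounding the absolute values of the covariances, Muirhead \cite[Theorem 1.1]{Mu23} proved \eqref{eq:decoupl} with the error $C\kappa/\varepsilon^2$. He also showed that no such inequality can have an error that decays faster than a Gaussian in $\varepsilon/\sqrt\kappa$ \cite[Proposition 1.7]{Mu23}.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}
\label{S3}

\subsection{Auxiliary results}
\label{S3.1}

For a continuous stationary field $f$ on $\R^d$, set
\[
q(r,\ell)=\P\big[\{f>\ell\}\cap B(0,2r)\text{ contains a path of diameter at least }r\big].
\]
The first proposition carries a bound on $q$ from one scale to all scales.

\begin{proposition}[Components above the seed level are small]\label{prop:small}
Let $f$ be a continuous centered stationary Gaussian field on $\R^d$ that satisfies \eqref{eq:decay} for some $\alpha\in(0,\infty)\setminus\{1\}$. There is $q_*=q_*(d,\alpha)>0$, and for each $\varepsilon>0$ there is $r_*=r_*(d,\alpha,C_0,\varepsilon)$, with the following property. If $q(r_0,\ell)\le q_*$ for some $r_0\ge r_*$ and $\ell\in\R$, then there are $c,C$ such that
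\[
q(r,\ell+\varepsilon)\le C\exp\big(-cr^{\alpha\wedge1}\big)\qquad\text{for all }r\ge r_0 .
\]
\end{proposition}

The second proposition is a deterministic statement about solutions of the Helmholtz equation.

\begin{proposition}[Existence of a crossing of sublinear cost]\label{prop:cheap}
There is $C_2$ such that for every sufficiently large $R$ there is $h\in\mathcal H$ with $\|h\|_{\mathcal H}^2\le C_2R^{3/4}$ and $h\ge1$ on a path that crosses $[0,R]^2$ from left to right.
\end{proposition}

\subsection{Proof of the main results given Propositions \ref{prop:small} and \ref{prop:cheap}}
\label{S3.2}

\begin{proof}[Proof of Theorem \ref{thm:general}]
A path of diameter at least $3R$ in $B(0,6R)$ has horizontal or vertical extent greater than $2R$. It therefore crosses, in the short direction, one of the twelve rectangles $[jR,(j+1)R]\times[-6R,6R]$, $-6\le j\le5$, or one of their rotations by $\pi/2$. Hence
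\[
q(3R,\ell/2)\le24\,\P[\Cross_{\ell/2}(R,12R)] .
\]
By Theorem \ref{thm:MRV}, there are arbitrarily large $r_0$ with $q(r_0,\ell/2)\le q_*$. We apply Proposition \ref{prop:small} at level $\ell/2$ with $\varepsilon=\ell/2$. Since $\P[\Cross_\ell(R)]\le q(R,\ell)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:bessel}, the upper bound is Theorem \ref{thm:general} with $\alpha=1/2$. For the lower bound, take $h$ from Proposition \ref{prop:cheap} and put $t=\ell+C_1\sqrt{\log R}$. On the event in \eqref{eq:sup}, the field $f+th$ exceeds $\ell$ along a left-right crossing of $[0,R]^2$. Thus \eqref{eq:CM} gives
\[
\P[\Cross_\ell(R)]\ge\tfrac14\exp\big(-C_2t^2R^{3/4}\big)\ge\exp\big(-CR^{3/4}\log R\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:largest}]
Let $r\ge1$. If $L_N>r$, then $\{f>\ell\}\cap[-N,N]^2$ contains a path of diameter exactly $r$. This path lies in $B(y,2r)$ for some $y\in\Z^2\cap[-N,N]^2$. By the bound on $q$ in the proof of Theorem \ref{thm:general},
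\[
\P[L_N>r]\le CN^2\exp(-cr^{1/2}).
\]
This is summable in $N$ if $r$ is a large multiple of $(\log N)^2$.

For the lower bound, let $R=c(\log N/\log\log N)^{4/3}$. If $c$ is small and $N$ is large, Theorem \ref{thm:main} gives $\P[\Cross_{\ell+1}(R)]\ge N^{-1/2}$. Place $N$ translates $U_1,\dots,U_N$ of $[0,R]^2$ in $[-N,N]^2$ at mutual distances at least $\sqrt N$. Let $A_i$ be the set of $\varphi\in C(U_i)$ for which $\{\varphi<-\ell\}$ contains no left-right crossing of $U_i$. These sets are increasing. Proposition \ref{prop:decoupl}, applied to $-f$ with $\varepsilon=1$ and $\kappa=CN^{-1/4}$, yields
\[
\P[L_N<R]\le(1-N^{-1/2})^N+(N+1)\exp(-cN^{1/4}).
\]
This is summable too, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{remark}
For fixed $r_0$, the hypothesis $q(r_0,\ell)\le q_*$ holds for all large $\ell$. The analogue of the random plane wave in $\R^d$ satisfies \eqref{eq:decay} with $\alpha=(d-1)/2$. For $d\ge4$, Proposition \ref{prop:small} therefore gives exponential decay at all sufficiently high levels, in contrast to Theorem \ref{thm:main}.
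\end{remark}

\section{Proof of Proposition \ref{prop:small} (components above the seed level are small)}
\label{S4}

A long path contains two separated pieces, each of almost half its diameter. Decoupling these pieces squares the probability, at the price of a combinatorial factor and a small increase of the level. We iterate this step and check that the increases have a small sum.

\subsection{Proof of Proposition \ref{prop:small} given a cascade estimate}
\label{S4.1}

\begin{lemma}\label{lem:cascade}
In the setting of Proposition \ref{prop:small}, there is $C_3=C_3(d)\ge1$ such that for all $r>0$, $\eta\in(0,1]$, $\ell\in\R$ and $\varepsilon>0$,
\[
q\big((2+5\eta)r,\ell+\varepsilon\big)\le C_3\eta^{-2d}\Big(q(r,\ell)^2+3\exp\Big(-\frac{\varepsilon^2(\eta r)^\alpha}{8C_0}\Big)\Big).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:small}]
If $\alpha>1$, let $\eta_k=(k+1)^{-2}$ for $k\ge0$. If $\alpha<1$, let $\eta_k=\eta$ for all $k$, where $\eta\in(0,1]$ is chosen so that $(2+5\eta)^\alpha<2$. In both cases $\eta_{k+1}\ge\eta_k/4$. Define
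\[
r_{k+1}=(2+5\eta_k)r_k,\qquad b_k=\frac{(\eta_k/4)^{2d}}{2C_3},\qquad q_*=b_0/e .
\]
Given $t_0\in(0,1]$, put $t_k=2^kt_0$ and define $\varepsilon_k>0$ by
\begin{equation}\label{eq:epsk}
3\exp\Big(-\frac{\varepsilon_k^2(\eta_kr_k)^\alpha}{8C_0}\Big)=b_k^2e^{-2t_k}.
\end{equation}
Let $\ell_k=\ell+\sum_{j<k}\varepsilon_j$. We claim that
\begin{equation}\label{eq:induction}
q(r_k,\ell_k)\le b_ke^{-t_k}\qquad\text{for all }k\ge0 .
\end{equation}
For $k=0$ this follows from $q(r_0,\ell)\le q_*$. If it holds for $k$, then Lemma \ref{lem:cascade} and \eqref{eq:epsk} give
\[
q(r_{k+1},\ell_{k+1})\le2C_3\eta_k^{-2d}b_k^2e^{-2t_k}=4^{-2d}b_ke^{-t_{k+1}}\le b_{k+1}e^{-t_{k+1}} .
\]
This proves \eqref{eq:induction}.

We now bound the total sprinkling. In the next two cases, constants depend only on $d$, $\alpha$ and $C_0$. By \eqref{eq:epsk},
\begin{equation}\label{eq:epsbound}
\varepsilon_k^2\le C\,\frac{1+t_k+\log(1/\eta_k)}{(\eta_kr_k)^\alpha}.
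\end{equation}
Fix $n\ge0$.

{\em (i)} Suppose that $\alpha>1$, and take $t_0=1$. Since $\sum_k\eta_k<\infty$, we have $2^kr_0\le r_k\le C2^kr_0$. Therefore $t_n\ge cr_n/r_0$, and \eqref{eq:epsbound} gives
\[
\sum_{k<n}\varepsilon_k\le Cr_0^{-\alpha/2}\sum_{k\ge0}(k+1)^{\alpha}\,2^{-k(\alpha-1)/2}\le Cr_0^{-\alpha/2}.
\]

{\em (ii)} Suppose that $\alpha<1$. Write $\lambda=2+5\eta$ and $\beta=\lambda^\alpha/2<1$, and take $t_0=\beta^n$. Then $r_k=\lambda^kr_0$ and $t_k=\lambda^{\alpha k}\beta^{n-k}$. Therefore $t_n=(r_n/r_0)^\alpha$, and \eqref{eq:epsbound} gives
\[
\sum_{k<n}\varepsilon_k\le Cr_0^{-\alpha/2}\sum_{k<n}\big(\lambda^{-\alpha k/2}+\beta^{(n-k)/2}\big)\le Cr_0^{-\alpha/2}.
\]

In both cases the bound does not depend on $n$. Choose $r_*$ so that it is at most $\varepsilon$ whenever $r_0\ge r_*$. Then \eqref{eq:induction} yields
\[
q(r_n,\ell+\varepsilon)\le\exp\big(-c(r_n/r_0)^{\alpha\wedge1}\big)\qquad\text{for all }n\ge0 .
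\]
Finally, let $r_n\le r<r_{n+1}$, so that $r<7r_n$. A path of diameter at least $r$ in $B(0,2r)$ contains a path of diameter exactly $r_n$. The latter lies in $B(y,2r_n)$ for some $y$ in a fixed $r_n$-net of $B(0,14r_n)$. Such a net can be chosen with a number of points that depends only on $d$. Hence $q(r,\ell+\varepsilon)\le Cq(r_n,\ell+\varepsilon)$, and the proposition follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:cascade}}
\label{S4.2}

Let $\Lambda$ be an $\eta r$-net of $B(0,14r)$ with $|\Lambda|^2\le C_3\eta^{-2d}$. For $y\in\Lambda$, put $U_y=B(y,(1+\eta)r)$. Let $A_y$ be the increasing set of those $\varphi\in C(U_y)$ for which $\{\varphi>\ell+\varepsilon\}$ contains a path of diameter at least $r$. By stationarity, $\P[f+\varepsilon\in A_y]\le q(r,\ell)$.

Write $r'=(2+5\eta)r\le 7r$, and suppose that $\{f>\ell+\varepsilon\}\cap B(0,2r')$ contains a path through two points $z,z'$ with $|z-z'|\ge r'$. Choose $y,y'\in\Lambda$ within distance $\eta r$ of $z$ and $z'$, respectively. Following the path from $z$ towards $z'$ until it first reaches distance $r$ from $z$, we see that $f\in A_y$. In the same way $f\in A_{y'}$. The distance between $U_y$ and $U_{y'}$ is at least
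\[
r'-2\eta r-2(1+\eta)r=\eta r .
\]
For each pair $y,y'\in\Lambda$ with this separation, we apply Proposition \ref{prop:decoupl} with $m=2$ and $\kappa=C_0(\eta r)^{-\alpha}$. Summing over these pairs proves the lemma. \qed

\section{Proof of Proposition \ref{prop:cheap} (existence of a crossing of sublinear cost)}
\label{S5}

Throughout this section $n$ is a large \emph{odd} integer. We construct a crossing of horizontal extent $n^4$ at a cost of order $n^3$. The crossing will lie in the rectangle
\[
D=[-n^4,2n^4]\times[-2n^3,2n^3].
\]

\subsection{Rerouting a segment along the kagome lattice}
\label{S5.1}

Consider the unit vectors
\[
v_1=(1,0),\qquad v_2=\big(\tfrac12,-\tfrac{\sqrt3}2\big),\qquad v_3=\big(\tfrac12,\tfrac{\sqrt3}2\big),
\]
which satisfy $v_1=v_2+v_3$. Let $\mathcal K_j=\{x: v_j\cdot x\in\pi+2\pi\Z\}$. Each $\mathcal K_j$ is a family of parallel lines, and those of $\mathcal K_1$ are vertical. Their union $\mathcal K=\mathcal K_1\cup\mathcal K_2\cup\mathcal K_3$ is a kagome lattice. We have
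\begin{equation}\label{eq:kagome}
\cos(v_1\cdot x)+\cos(v_2\cdot x)+\cos(v_3\cdot x)=-1\qquad\text{for }x\in\mathcal K,
\end{equation}
because on $\mathcal K_j$ the $j$-th term equals $-1$ and the other two cancel. Every face of $\mathcal K$ is a convex polygon contained in a face of $\mathcal K_1\cup\mathcal K_2$, and so has diameter at most $4\pi$.

Write each $m\in\{0,\dots,n^2-1\}$ as $m=an+b$ with $a,b\in\{0,\dots,n-1\}$, and define
\begin{equation}\label{eq:ym}
y_m=an^3v_1+2bn^2v_2,\qquad I_m=\{y_m+sv_3: 0\le s\le3n^2\}.
\end{equation}
The projection of the segment $I_m$ on the horizontal axis is $[mn^2,(m+\frac32)n^2]$. Let $\Gamma_m\subset\mathcal K$ be the union of the boundaries of those closed faces of $\mathcal K$ that meet $I_m$. This set is path-connected, and its horizontal projection contains that of $I_m$. It lies within distance $4\pi$ of $I_m$, and hence in $D$.

The projections of $\Gamma_m$ and $\Gamma_{m+1}$ share an interval of length $n^2/2>2\pi$. Some line of $\mathcal K_1$ therefore meets both sets, and it joins them inside $D$. Consequently,
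\begin{equation}\label{eq:path}
(\mathcal K_1\cap D)\cup\bigcup_m\Gamma_m\quad\text{contains a left-right crossing of }[0,n^4]\times[-2n^3,2n^3].
\end{equation}

The function $h$ will be a sum of three modulated plane waves. The next lemma lists what we need from their envelopes. It is proved in Section \ref{S5.3}.

\begin{lemma}\label{lem:envelopes}
There is $C_4$ such that for all large odd $n$ there are functions $E_1,E_2,E_3:\R^2\to\mathbb C$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The functions $h_j(x)=\re\big(E_j(x)e^{iv_j\cdot x}\big)$ belong to $\mathcal H$, and $\|h_j\|_{\mathcal H}^2\le C_4n^3$.
\item On $D$ we have $|E_1-1|\le\frac1{14}$. On each $\Gamma_m$ we have $|E_2-1|\le\frac1{14}$ and $|E_3-1|\le\frac1{14}$.
\item On $D$ we have $|E_2-\overline{E_3}|\le\frac{15}{14}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:cheap}]
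Let $h=-\frac32h_1-h_2-h_3$. By (a), $\|h\|_{\mathcal H}^2\le Cn^3$. For $x\in\Gamma_m$, property (b) and \eqref{eq:kagome} give
\[
h(x)\ge1-\tfrac12\cos(v_1\cdot x)-\tfrac72\cdot\tfrac1{14}\ge\tfrac14 .
\]
For $x\in\mathcal K_1\cap D$ we have $e^{iv_1\cdot x}=-1$ and $e^{iv_3\cdot x}=-e^{-iv_2\cdot x}$. Hence, by (b) and (c),
\[
h(x)=\tfrac32\re E_1(x)-\re\Big(\big(E_2(x)-\overline{E_3(x)}\big)e^{iv_2\cdot x}\Big)\ge\tfrac32\cdot\tfrac{13}{14}-\tfrac{15}{14}\ge\tfrac14 .
\]
Thus $4h\ge1$ on the crossing in \eqref{eq:path}. Given a large $R$, choose an odd $n$ with $R\le n^4\le2R$. Then $4n^3\le R$, and the translate of $4h$ by $(0,2n^3)$ has the required properties.
\end{proof}

\subsection{Estimates for a single beam}
\label{S5.2}

Fix a smooth even probability density $\chi$ supported in $[-1,1]$ whose Fourier transform $\widehat\chi(\xi)=\int e^{i\xi t}\chi(t)\,dt$ is non-negative. The convolution of an even bump function with itself will do. Then $\widehat\chi$ is even, and
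\begin{equation}\label{eq:chi}
0\le\widehat\chi\le1,\qquad 1-\widehat\chi(\xi)\le|\xi|,\qquad\widehat\chi(\xi)\le C/|\xi| .
\end{equation}
In the rest of Section \ref{S5}, unnumbered constants and those implicit in $O(\cdot)$ depend only on $\chi$.

For a unit vector $v$ and a width $w\ge2$, define
\[
\theta_t=\sqrt{1-t^2/w^2}\;v+\frac tw\,v^\perp\in S^1\quad(|t|\le1),\qquad
G_{v,w}(z)=\int e^{i(\theta_t-v)\cdot z}\chi(t)\,dt .
\]
The \emph{beam} with direction $v$, width $w$ and focus $y$ is the function $x\mapsto G_{v,w}(x-y)e^{iv\cdot x}$. Its \emph{axis} is the line $y+\R v$.

\begin{lemma}\label{lem:beam}
Let $G=G_{v,w}$ and $z=sv+uv^\perp$.
\begin{enumerate}[label=(\alph*)]
\item $|G(z)|\le1$ and $|G(z)-\widehat\chi(u/w)|\le|s|/w^2$.
\item If $s\ne0$, then $|G(z)|\le Cw|s|^{-1/2}$.
\item If $u\neq0$ and $|u|\ge4|s|/w$, then $|G(z)|\le Cw^2/u^2$.
\item For every finite $Y\subset\R^2$, the function $h(x)=\re\sum_{y\in Y}G(x-y)e^{iv\cdot x}$ belongs to $\mathcal H$, and
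\[
\|h\|_{\mathcal H}^2\le Cw\sum_{y,y'\in Y}|G(y'-y)| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(\tau)=1-\sqrt{1-\tau^2}$. Then $G(z)=\int e^{i\Phi(t)}\chi(t)\,dt$ with $\Phi(t)=ut/w-s\,g(t/w)$. For $|\tau|\le1/2$,
\[
0\le g(\tau)\le\tau^2,\qquad|g'(\tau)|\le2|\tau|,\qquad1\le g''(\tau)\le2,\qquad|g'''(\tau)|\le4 .
\]
Part (a) follows from $|\Phi(t)-ut/w|\le|s|/w^2$.

For (b) we use van der Corput's lemma \cite[Chapter VIII, \S1.2]{St93}: if $|\Phi''|\ge\lambda>0$ on $[-1,1]$, then $|\int e^{i\Phi}\chi|\le C\lambda^{-1/2}\int|\chi'|$. Here we may take $\lambda=|s|/w^2$.

Under the hypothesis of (c), we have on $[-1,1]$
\[
|\Phi'|\ge\frac{|u|}w-\frac{2|s|}{w^2}\ge\frac{|u|}{2w},\qquad|\Phi''|+|\Phi'''|\le\frac{4|s|}{w^2}\le\frac{|u|}w .
\]
Two integrations by parts then give
\[
|G(z)|\le\int\Big|\Big(\frac1{\Phi'}\Big(\frac\chi{\Phi'}\Big)'\Big)'\Big|\,dt\le C\frac{w^2}{u^2}.
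\]

For (d), put $P(t)=\sum_{y\in Y}e^{-i(\theta_t-v)\cdot y}$, so that $h(x)=\re\int e^{i\theta_t\cdot x}P(t)\chi(t)\,dt$. The map $t\mapsto\theta_t$ is injective, with speed $|\dot\theta_t|\ge1/w$. Hence $h$ has the form \eqref{eq:herglotz}, with $\phi(\theta_t)=2\pi P(t)\chi(t)/|\dot\theta_t|$ and $\phi=0$ on the rest of the circle. It follows that
\[
\|h\|_{\mathcal H}^2\le2\pi\int\frac{|P(t)|^2\chi(t)^2}{|\dot\theta_t|}\,dt\le Cw\int|P(t)|^2\chi(t)\,dt=Cw\sum_{y,y'\in Y}G(y'-y).\qedhere
\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:envelopes}}
\label{S5.3}

Let $M\ge8$ be a constant, to be chosen at the end. We write $o(1)$ for quantities that tend to zero as $n\to\infty$ with $M$ fixed, uniformly in $x\in D$. We use three families of beams, with the following directions, widths and foci:
\[
\begin{array}{c|c|c|c}
\text{direction}&\text{width}&\text{set of foci}&\text{number of beams}\\ \hline
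v_1&w_1=Mn^3&Y_1=\{0\}&1\\[2pt]
v_2&w_2=Mn^2&Y_2=\{an^3v_1:0\le a<n\}&n\\[2pt]
v_3&w_3=M^2n&Y_3=\{y_m:0\le m<n^2\}&n^2
\end{array}
\]
All foci lie in $D$. By \eqref{eq:ym}, every point of $Y_3$ lies on an axis of the second family. Write $G_j=G_{v_j,w_j}$ and define
\[
E_j(x)=\sum_{y\in Y_j}G_j(x-y).
\]

\medskip\noindent
{\bf Step 1: at most one beam of each family matters at a given point.}
Put $d_2=n^3$ and $d_3=n^2$. The axes of the second family cross the horizontal axis at distinct multiples of $d_2$. For $m=an+b$, the axis of the third family through $y_m$ crosses the horizontal axis at
\[
y_m+2bn^2v_3=(an+2b)\,d_3\,v_1 .
\]
Since $n$ is odd and $0\le b<n$, the integer $an+2b$ determines $a$ and $b$. So for $j\in\{2,3\}$, the distance between the axes of any two beams of family $j$ is a non-zero multiple of $\frac{\sqrt3}2d_j$.

Let $j\in\{2,3\}$, $x\in D$ and $y\in Y_j$, and write $x-y=sv_j+uv_j^\perp$. The vertical component of $x-y$ is $\pm\frac{\sqrt3}2s+\frac12u$, and its absolute value is at most $4n^3$. Therefore
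\begin{equation}\label{eq:su}
|s|\le5n^3+|u| .
\end{equation}
Call $y$ \emph{active at $x$} if $|u|<d_j/3$. Because $\frac23<\frac{\sqrt3}2$, at most one point of $Y_j$ is active at $x$. If $y$ is not active, then $|u|\ge n^2/3$, and \eqref{eq:su} gives $|s|\le16n|u|\le w_j|u|/4$. So Lemma \ref{lem:beam}(c) applies. Using the spacing of the axes and $w_j/d_j\le M^2/n$, we obtain
\begin{equation}\label{eq:inactive}
\sum_{y\in Y_j\text{ not active at }x}|G_j(x-y)|\le C\sum_{k\ge1}\Big(\frac{w_j}{kd_j}\Big)^2=o(1).
\end{equation}

\medskip\noindent
{\bf Step 2: the norms.}
By \eqref{eq:inactive} and Lemma \ref{lem:beam}(a), for $j\in\{2,3\}$,
\begin{equation}\label{eq:total}
\sum_{y\in Y_j}|G_j(x-y)|\le1+o(1)\qquad\text{for }x\in D .
\end{equation}
The same bound is trivial for $j=1$. We apply it with $x\in Y_j$ and use Lemma \ref{lem:beam}(d). This gives
\[
\|h_j\|_{\mathcal H}^2\le Cw_j|Y_j|\le CM^2n^3,
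\]
which is property (a).

\medskip\noindent
{\bf Step 3: the envelopes along the path.}
Lemma \ref{lem:beam}(a) and \eqref{eq:chi} show that on $D$,
\[
|E_1-1|\le\frac{2n^3}{w_1}+\frac{2n^4}{w_1^2}=\frac2M+o(1).
\]
Let $\rho(x)$ be the distance from $x$ to the union of the axes of the second family. We claim that
\begin{equation}\label{eq:E2}
E_2(x)=\widehat\chi\big(\rho(x)/w_2\big)+o(1)\qquad\text{for }x\in D .
\end{equation}
If no point of $Y_2$ is active at $x$, then $\rho(x)\ge n^3/3$, and both sides are $o(1)$ by \eqref{eq:inactive} and \eqref{eq:chi}. Otherwise the active point has $|u|=\rho(x)$ and, by \eqref{eq:su}, $|s|\le6n^3$. Since $n^3/w_2^2=o(1)$, the claim follows from Lemma \ref{lem:beam}(a) and \eqref{eq:inactive}.

Now let $x\in\Gamma_m$. Then $\rho(x)\le|x-y_m|\le4n^2$, so \eqref{eq:E2} and \eqref{eq:chi} give $|E_2(x)-1|\le4/M+o(1)$. In the third family the active point is $y_m$, with $|u|\le4\pi$ and $|s|\le4n^2$. Hence
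\[
|E_3(x)-1|\le\frac{4\pi}{w_3}+\frac{4n^2}{w_3^2}+o(1)=\frac4{M^4}+o(1).
\]

\medskip\noindent
{\bf Step 4: the second and third families do not block the vertical lines.}
We show that
\begin{equation}\label{eq:block}
\big|E_2(x)-\overline{E_3(x)}\big|\le1+O(1/M)+o(1)\qquad\text{for }x\in D .
\end{equation}
If $\rho(x)\ge M^2n^2$, then $|E_2(x)|\le C/M+o(1)$ by \eqref{eq:E2} and \eqref{eq:chi}. In this case \eqref{eq:block} follows from \eqref{eq:total}.

Suppose instead that $\rho(x)<M^2n^2$. By \eqref{eq:E2}, the number $E_2(x)$ is within $o(1)$ of the real interval $[0,1]$. It therefore suffices to show that $E_3(x)$ is within $O(1/M)+o(1)$ of the same interval. If no point of $Y_3$ is active at $x$, this follows from \eqref{eq:inactive}.

Otherwise let $y\in Y_3$ be the active point, and write $x-y=sv_3+uv_3^\perp$, with $|u|<n^2/3$. The point $y$ lies on an axis of the second family, and $x$ is within distance $M^2n^2$ of such an axis. Hence the number
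\[
v_2^\perp\cdot(x-y)=\tfrac{\sqrt3}2s-\tfrac12u
\]
is within $M^2n^2$ of $\frac{\sqrt3}2n^3\Z$. It follows that $s$ is within $2M^2n^2$ of $n^3\Z$. For large $n$ this leaves two cases.

{\em (i)} If $|s|\le2M^2n^2$, then Lemma \ref{lem:beam}(a) shows that $G_3(x-y)$ is within $2/M^2$ of $\widehat\chi(u/w_3)\in[0,1]$.

{\em (ii)} If $|s|\ge n^3/2$, then Lemma \ref{lem:beam}(b) gives $|G_3(x-y)|\le CM^2n^{-1/2}=o(1)$.

In both cases \eqref{eq:inactive} completes the proof of \eqref{eq:block}.

\medskip
Choose first $M$ and then $n$ sufficiently large. Steps 3 and 4 then give properties (b) and (c). \qed

\appendix

\section{Proof of Proposition \ref{prop:decoupl}}
\label{A}

Muirhead's proof in \cite{Mu23} shifts the field by an auxiliary Gaussian variable of variance $\kappa$, and then estimates a covariance. We use shifts of the same size, but compare two Gaussian vectors directly. One has dependent blocks and independent shifts, and the other has independent blocks and a common shift. The comparison is the block form of Slepian's inequality, which goes back to \cite{Sl62,JPP83}.

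\medskip\noindent
$\bullet$ {\bf Finite sets.}
Assume that each $U_i$ is finite, and write $X_i=f|_{U_i}$. Let $X_1',\dots,X_m'$ be independent vectors such that $X_i'$ has the law of $X_i$. Let $Z_0,\dots,Z_m$ be independent real $\mathcal N(0,\kappa)$ variables, independent of everything else. Define
\[
W=(X_i+Z_i)_{1\le i\le m},\qquad W'=(X_i'+Z_0)_{1\le i\le m},
\]
where a scalar is added to every coordinate of a block. The Gaussian vectors $W$ and $W'$ have the same mean. Their covariance matrices $\Sigma$ and $\Sigma'$ agree on the diagonal blocks. If the coordinates $p$ and $p'$ lie in different blocks, then $\Sigma_{pp'}\le\kappa=\Sigma'_{pp'}$.

Fix $\delta\in(0,\varepsilon)$ and put $\gamma=(\varepsilon-\delta)/2$. Let $F_i(x)=\int \mathbf 1_{A_i}(x+\xi)\psi_i(\xi)\,d\xi$, where $\psi_i$ is a smooth probability density supported in $[0,\delta]^{U_i}$. Then $F_i$ is smooth with bounded derivatives, it is non-decreasing in each coordinate, and
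\[
\mathbf 1_{A_i}(x)\le F_i(x)\le\mathbf 1_{A_i}(x+\delta).
\]
The function $F(x_1,\dots,x_m)=\prod_iF_i(x_i+\gamma)$ satisfies $\partial_p\partial_{p'}F\ge0$ whenever $p$ and $p'$ lie in different blocks. Let $W_t$ be a Gaussian vector with the mean of $W$ and covariance matrix $(1-t)\Sigma+t\Sigma'$. Gaussian integration by parts gives
\[
\E[F(W')]-\E[F(W)]=\frac12\int_0^1\sum_{p,p'}\big(\Sigma'_{pp'}-\Sigma_{pp'}\big)\,\E\big[\partial_p\partial_{p'}F(W_t)\big]\,dt\ge0 .
\]

If $X_i\in A_i$ and $Z_i\ge-\gamma$ for all $1\le i\le m$, then $F(W)=1$. If $Z_0\le\gamma$, then $F(W')\le\prod_i\mathbf 1_{A_i}(X_i'+\varepsilon)$. With $\tau=\P[Z_0>\gamma]\le\exp(-\gamma^2/(2\kappa))$, we conclude that
\[
\P[X_i\in A_i\text{ for all }i]\le\E[F(W)]+m\tau\le\E[F(W')]+m\tau\le\prod_{i=1}^m\P[X_i+\varepsilon\in A_i]+(m+1)\tau .
\]
Letting $\delta\downarrow0$ proves \eqref{eq:decoupl} for finite sets.

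\medskip\noindent
$\bullet$ {\bf Compact sets.}
For $k\ge1$, choose a finite set $N_i\subset U_i$ and a continuous partition of unity $(\zeta_x)_{x\in N_i}$ on $U_i$ such that $\zeta_x$ is supported in $B(x,1/k)$. Put $f_{i,k}=\sum_{x\in N_i}f(x)\zeta_x$. The map $f|_{N_i}\mapsto f_{i,k}$ preserves order and commutes with the addition of constants. Moreover, $f_{i,k}\to f$ uniformly on $U_i$ almost surely.

Fix $\delta\in(0,\varepsilon/2)$. The event $\{f_{i,k}+\delta\in A_i\}$ is an increasing event of $f|_{N_i}$. The finite case, with sprinkling $\varepsilon-2\delta$, gives
\[
\P[f_{i,k}+\delta\in A_i\text{ for all }i]\le\prod_{i=1}^m\P[f_{i,k}+\varepsilon-\delta\in A_i]+(m+1)\exp\Big(-\frac{(\varepsilon-2\delta)^2}{8\kappa}\Big).
\]
With probability tending to one as $k\to\infty$, we have $|f_{i,k}-f|\le\delta$ on $U_i$ for every $i$. On this event, $f\in A_i$ implies $f_{i,k}+\delta\in A_i$, and $f_{i,k}+\varepsilon-\delta\in A_i$ implies $f+\varepsilon\in A_i$. Letting $k\to\infty$ and then $\delta\downarrow0$ proves \eqref{eq:decoupl}. \qed

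\end{document}
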